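\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,a4wide,enumerate,esint}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\Xr}{X_{\mathrm{reg}}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RCD}{RCD}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
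\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remin}[thm]{Reminder}
\numberwithin{equation}{section}

\begin{document}

\title{Scalar curvature stability for manifolds with non-zero $\alpha$-invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M_i,g_i)$ be closed connected spin $n$-manifolds with non-zero $\alpha$-invariant, scaled so that the first positive Laplace eigenvalue is $1$, and suppose that $\scal_{g_i}\ge -o(1)$. Then a subsequence converges, in the sense of Dirichlet energies, to a compact $\RCD(0,n)$ space. Unless the volumes tend to zero, the limit is a Ricci-flat manifold with a parallel spinor away from a closed set of codimension four, and the metrics converge uniformly outside sets of small volume. No bound on the Ricci curvature is assumed. This gives stability of the Lichnerowicz--Hitchin rigidity theorem. It applies to the K3 surface and to every simply connected closed manifold of dimension at least five without positive scalar curvature metrics.

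The proof uses a harmonic spinor to turn gradients of functions into spinor fields. The gradients then inherit the estimates which a scalar curvature bound provides for spinors.
\end{abstract}

\maketitle

\section{Introduction}

A rigidity theorem for scalar curvature raises a stability problem: is a metric which almost satisfies the curvature bound close to a rigid one? We study this problem for the oldest rigidity theorem of the subject. Recall that the $\alpha$-invariant of a closed spin manifold is the $KO$-valued index of its Dirac operator, and that it refines the $\hat A$-genus.

\begin{thm}[Lichnerowicz, Hitchin; see \cite{Hit,LM}]\label{LH}
Let $(M,g)$ be a closed connected Riemannian spin manifold with $\alpha(M)\neq0$ and $\scal_g\ge0$.

Then $(M,g)$ carries a non-zero parallel spinor and is Ricci-flat.
\end{thm}

By a theorem of Stolz \cite{Sto}, a simply connected closed manifold of dimension at least five fails to admit positive scalar curvature exactly if it is spin with $\alpha\ne0$. Theorem \ref{LH} is thus the simply connected counterpart of the rigidity of flat tori.

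The stability problem for tori was posed by Gromov \cite{Gro}, and Sormani \cite{Sor} surveys the programme which grew out of it. Dong--Song \cite{DS} proved stability of the positive mass theorem in dimension three, and Wang--Zhang \cite{WZ} in all dimensions. Hirsch--Zhang \cite{HZ} proved stability of Llarull's theorem. In these results the model space is known in advance, and the hypotheses supply a map to it.

For Theorem \ref{LH} there is neither a model nor a map, so the Ricci-flat space has to be constructed. The earlier results known to us assume considerably more than a scalar curvature bound. Dai--Wang--Wei \cite{DWW} work near a given metric with a parallel spinor. Kapovitch--Lott \cite{KL} show that a spin $4$-manifold with $\hat A\neq0$ is a K3 surface if it is non-collapsed and almost Ricci-flat. The compactness theory of Lee--Naber--Neumayer \cite{LNN} requires almost Euclidean entropy. Bryden--Xie \cite{BX} combine spinors with $\RCD$ spaces in their work on stability for tori and for the positive mass theorem, under a lower Ricci bound.

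In this paper we assume a scalar curvature bound only, and obtain the Ricci bound as a conclusion. Distances are unstable under scalar curvature bounds, as the drawstrings of Kazaras--Xu \cite{KX} show. We therefore use convergence of Dirichlet energies, in the tradition of Kasue--Kumura \cite{KK} and Kuwae--Shioya \cite{KS}.

\begin{remin}
An $\RCD(0,n)$ space is a metric measure space $(X,d,m)$ with non-negative Ricci curvature and dimension at most $n$ in the synthetic sense, whose energy $\cE(f)=\int|\nabla f|^2dm$ is a quadratic form \cite{AGS,EKS}. We allow $X$ to be a point. There is an integer $\dim X\le n$ such that the tangent cone at almost every point is $\R^{\dim X}$ \cite{BS}. We denote by $\Xr$ the set of points with tangent cone $\R^n$.
\end{remin}

On a closed Riemannian manifold $M_i$, let $m_i$ be the volume measure normalised to mass one, and let $E(f)=\int|\nabla f|^2dm_i$.

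\begin{dfn}\label{conv}
Let $(X,d,m)$ be a compact $\RCD(0,n)$ space and let $\pi_i\colon M_i\to X$ be Borel maps with $(\pi_i)_*m_i\to m$ weakly. We write $f_i\to f$ if for every $\eta>0$ there is $f'\in C(X)$ with $\|f-f'\|_2+\limsup\|f_i-f'\circ\pi_i\|_2<\eta$. We say that $M_i$ \emph{converges in energy} to $X$ if the following hold.
\begin{enumerate}[(a)]
\item Every sequence with $\|f_i\|_\infty+E(f_i)$ bounded has a convergent subsequence, and $\cE(f)\le\liminf E(f_i)$ whenever $f_i\to f$.
\item Every bounded $f\in W^{1,2}(X)$ is the limit of such a sequence with $E(f_i)\to\cE(f)$.
\end{enumerate}
\end{dfn}

Our first result is a compactness theorem. Let $\lambda_1$ denote the first positive eigenvalue of the Laplacian on functions.

\begin{thmx}\label{A}
Let $(M_i,g_i)$ be closed connected Riemannian spin manifolds of dimension $n\ge3$ with
\[
\alpha(M_i)\neq0,\qquad \lambda_1(M_i,g_i)\ge1,\qquad \liminf_{i\to\infty}\,\min\scal_{g_i}\ge0 .
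\]

Then a subsequence converges in energy to a compact $\RCD(0,n)$ space $X$.
\end{thmx}

The second result identifies the non-collapsed limits.

\begin{thmx}\label{B}
The subsequence and the maps $\pi_i$ in Theorem \ref{A} can be chosen as follows. If $\dim X<n$, then $\vol(M_i,g_i)\to0$. If $\dim X=n$, then
\begin{enumerate}[(a)]
\item $\Xr$ is open, and $X\setminus\Xr$ has Hausdorff dimension at most $n-4$,
\item $\Xr$ is a smooth Ricci-flat spin manifold $(\Xr,g)$ with a non-zero parallel spinor,
\item $\vol(M_i,g_i)\to\vol(\Xr,g)\in(0,\infty)$,
\item $\pi_i$ restricts to a smooth embedding $\Omega_i\to\Xr$ of an open set $\Omega_i\subset M_i$, where
\[
\vol(M_i\setminus\Omega_i,g_i)\to0,\qquad \sup_{\Omega_i}|\pi_i^*g-g_i|_{g_i}\to0 .
\]
\end{enumerate}
\end{thmx}

\begin{rem}
\begin{enumerate}[(a)]
\item The condition on $\lambda_1$ fixes the scale on which the scalar curvature is measured. The diameter cannot serve this purpose. A tiny Ricci-flat K3 surface can be joined to the unit sphere by a Gromov--Lawson neck with $\scal\ge-\eps$, and the result looks like the sphere.
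\item Collapse and singularities of codimension four both occur already for Ricci-flat metrics on K3. Under a two-sided Ricci bound, the estimate in Theorem \ref{B}(a) is due to Cheeger--Naber \cite{CN}.
\item The $\alpha$-invariant is used only to produce a non-zero harmonic spinor.
\item In contrast to \cite{DS,WZ}, we make no assertion about the area of $\partial\Omega_i$ or about distances in $\Omega_i$.
\end{enumerate}
\end{rem}

No upper volume bound is assumed in Theorem \ref{B}. This leads to an inequality for a single metric.

\begin{thmx}\label{C}
For $n\ge3$ there is a constant $C(n)$ with the following property. Let $(M,g)$ be a closed connected Riemannian spin $n$-manifold with $\alpha(M)\ne0$ and $\scal_g\ge-\Lambda$, where $\Lambda\ge0$. Then
\[
\lambda_1(M,g)\le C(n)\bigl(\vol(M,g)^{-2/n}+\Lambda\bigr).
\]
\end{thmx}

With Ricci curvature in place of scalar curvature this inequality is classical \cite{Bus}. Without a curvature bound, $\lambda_1\vol^{2/n}$ is unbounded on every closed manifold of dimension $n\ge3$ \cite{CD}. The topological assumption is also needed, as one sees by connecting unit spheres along expander graphs through necks of positive scalar curvature.

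Our method is related to an idea of Cecchini--Hanke--Schick \cite{CHS}. In their proof of Llarull's theorem for Lipschitz maps, Clifford multiplication ties the merely measurable differential of the map to a harmonic spinor. The Sobolev regularity of the spinor then prevents the differential from changing its orientation. We apply a similar transfer of regularity to all functions on $M$ at once. For exactly parallel spinors, the identification of tensors with spinor fields is a familiar tool \cite{Wan,DWW}.

The paper is organised in the following way. In Section \ref{s:grad} we show that Clifford multiplication with a harmonic spinor almost intertwines the heat flows on functions and on spinors. In Section \ref{s:limit} we deduce a Bakry--Ledoux gradient estimate in the limit and construct $X$. Section \ref{s:entropy} bounds the volume of $M_i$ in terms of $X$. It rests on a Fisher information inequality for the spinor heat kernel which holds without error terms at all scales. In Section \ref{s:reg} we pass the spinor and the orientation to the limit. They force smoothness at regular points, and they exclude folds and cone angles. The main theorems are assembled in Section \ref{s:proofs}.

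\section{Gradients as spinor fields}\label{s:grad}

Let $M=M_i$ be as in Theorem \ref{A}. We often omit the index $i$. Choose $\eps=\eps_i\to0$ with $\scal\ge-4\eps$ and, discarding finitely many $i$, with $0<\eps\le\frac14$. Integrals and $L^p$-norms refer to $m=m_i$. We put $\Delta=\dv\nabla$ and $P_t=e^{t\Delta}$.

We work with the real spinor bundle $S=P_{\Spin}(M)\times_{\Spin(n)}\Cl_n$ and its Dirac operator $D$, see \cite[II.7]{LM}. The Schr\"odinger--Lichnerowicz formula reads
\begin{equation}\label{SL}
D^2+\eps=\nabla^*\nabla+s,\qquad s=\tfrac14\scal+\eps\ge0 .
\end{equation}
Since $\alpha(M)\ne0$, there is a spinor field $\psi$ with $D\psi=0$ and $\|\psi\|_2=1$. By \eqref{SL} we have $\|\nabla\psi\|_2^2\le\eps$. Kato's inequality and $\lambda_1\ge1$ give $\||\psi|-1\|_2\le2\sqrt\eps$. Hence the Lipschitz field $\varphi=\psi/\max(1,|\psi|)$ satisfies
\begin{equation}\label{phi}
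|\varphi|\le1,\qquad\|\nabla\varphi\|_2\le\sqrt\eps,\qquad\|1-|\varphi|\|_2\le2\sqrt\eps .
\end{equation}
Set $Q_t=e^{-t(D^2+\eps)}$.

\begin{lem}\label{dom}
For every $\Phi\in L^2(M,S)$ and $t>0$ we have, pointwise,
\[
|Q_t\Phi|\le P_t|\Phi|,\qquad |Q_t\Phi|^2+\frac{2t}n|DQ_t\Phi|^2\le P_t|\Phi|^2 .
\]
\end{lem}

\begin{proof}
The first inequality is the domination of semigroups \cite{HSU} for \eqref{SL}. For $\Phi_r=Q_r\Phi$ we have $(\partial_r-\Delta)|\Phi_r|^2\le-2|\nabla\Phi_r|^2\le-\frac2n|D\Phi_r|^2$. Therefore
\[
P_t|\Phi|^2-|\Phi_t|^2\ge\frac2n\int_0^tP_{t-r}|D\Phi_r|^2\,dr .
\]
Since $D$ commutes with $Q_{t-r}$, the integrand is at least $|D\Phi_t|^2$.
\end{proof}

\begin{prop}\label{inter}
Let $f=f_i$ be uniformly bounded functions and fix $t>0$. Put $f_t=P_tf$ and $\Theta_t=DQ_t(f\varphi)$. Then $\Theta_t$ is bounded in $L^\infty\cap W^{1,2}$, uniformly in $i$, and as $i\to\infty$
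\[
\|\Theta_t-\nabla f_t\cdot\varphi\|_2\to0,\qquad\|D\Theta_t+(\Delta f_t)\varphi\|_2\to0,\qquad\int(1-|\varphi|^2)|\nabla f_t|^2\to0 .
\]
\end{prop}

\begin{proof}
The bounds follow from Lemma \ref{dom}, \eqref{SL} and the spectral theorem. We shall use
\[
D(f_r\varphi)=\nabla f_r\cdot\varphi+f_rD\varphi,\qquad D(\nabla f_r\cdot\varphi)=-(\Delta f_r)\varphi-2\nabla_{\nabla f_r}\varphi-\nabla f_r\cdot D\varphi .
\]
Let $|\Xi|\le1$ and $\Xi_r=Q_{t-r}\Xi$. In the derivative of $(f_r\varphi,\Xi_r)$ the terms containing $\Delta f_r$ cancel, and \eqref{phi} gives
\[
\Bigl|\frac d{dr}(f_r\varphi,\Xi_r)\Bigr|\le C\sqrt\eps\,\bigl(\|\nabla f_r\|_2+\|f\|_\infty\|D\Xi_r\|_2\bigr)+\eps\|f\|_\infty .
\]
Here $\|\nabla f_r\|_2\le r^{-1/2}\|f\|_\infty$ and $\|D\Xi_r\|_2\le(t-r)^{-1/2}$. Integrating over $r$ and varying $\Xi$, we see that $R(t)=Q_t(f\varphi)-f_t\varphi$ tends to zero in $L^1$. As it is bounded, it tends to zero in $L^2$, locally uniformly in $t$. Since $\|R''(t)\|_2\le Ct^{-2}\|f\|_\infty$, also $\|R'(t)\|_2\to0$. This is the second assertion.

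Up to errors tending to zero we now have
\[
(\Theta_t,\nabla f_t\cdot\varphi)=(D\Theta_t,f_t\varphi)=\|\Theta_t\|_2^2,\qquad (D\Theta_t,f_t\varphi)=-\int|\varphi|^2f_t\Delta f_t=E(f_t).
\]
Expanding the square yields
\[
\|\Theta_t-\nabla f_t\cdot\varphi\|_2^2+\int(1-|\varphi|^2)|\nabla f_t|^2\to0 .\qedhere
\]
\end{proof}

\section{The limit space}\label{s:limit}

From now on, limits in $i$ are taken along a fixed non-principal ultrafilter, and ``for large $i$'' refers to this ultrafilter. We return to subsequences in Section \ref{s:proofs}.

Let $\cB$ be the algebra of sequences $f_i\in W^{1,2}(M_i)$ with $\|f_i\|_\infty+E(f_i)$ bounded. It is closed under composition with Lipschitz functions. The functional $\lim\int f_i\,dm_i$ defines a probability measure $m$ on the Gelfand spectrum of the uniform closure of $\cB$. Each $(f_i)\in\cB$ thus \emph{represents} a function $f\in L^\infty(m)$, and these functions are dense in $L^2(m)$. For $p=1,2$, we say that $a_i\to a$ in $L^p$ if $\lim\|a_i-f_i\|_p+\|a-f\|_p$ can be made arbitrarily small with $(f_i)\in\cB$.

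The operators $P_t$ act on $\cB$ and induce a symmetric Markov semigroup on $L^2(m)$. It is strongly continuous because $\|f_i-P_tf_i\|_2^2\le tE(f_i)$, and its spectral gap is at least $1$. Let $\cE$ be its Dirichlet form and $\Delta$ its generator. From $(f_i-P_tf_i,f_i)\le tE(f_i)$ we obtain
\[
\cE(f)\le\lim E(f_i)\qquad\text{for }(f_i)\in\cB .
\]

\begin{dfn}
A sequence $(f_i)\in\cB$ is \emph{tight} if $\cE(f)=\lim E(f_i)$.
\end{dfn}

The tight sequences form the kernel of the non-negative quadratic form $\lim E-\cE$. Hence they form a vector space, and
\begin{equation}\label{tight}
\lim E(f_i,h_i)=\cE(f,h)\qquad\text{if $(f_i)$ is tight and }(h_i)\in\cB .
\end{equation}
For $(f_i)\in\cB$ and $t>0$, difference quotients in $t$ show that $\Delta P_tf_i\to\Delta P_tf$ in $L^2$. So $(P_tf_i)$ is tight. By a diagonal argument, every bounded function in the domain of $\cE$ has a tight representative.

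\begin{prop}\label{BL}
The form $\cE$ is strongly local and has a carr\'e du champ $\Gamma$. For tight sequences, $|\nabla f_i|^2\to\Gamma(f)$ in $L^1$. If $f\in L^\infty$ and $t>0$, then $\Gamma(P_tf)$ is bounded and has finite energy. For all $f$ of finite energy,
\begin{equation}\label{eBL}
\Gamma(P_tf)+\frac{2t}n(\Delta P_tf)^2\le P_t\Gamma(f).
\end{equation}
\end{prop}

\begin{proof}
Let $(f_i)\in\cB$. By Proposition \ref{inter}, $(|\Theta_t|^2)\in\cB$ and $\||\nabla P_tf_i|^2-|\Theta_t|^2\|_1\to0$. If $(f_i)$ is tight, then $\lim E(f_i-P_tf_i)=\cE(f-P_tf)$ tends to zero with $t$. Hence $|\nabla f_i|^2$ converges in $L^1$. Its limit $\Gamma(f)$ depends only on $f$, satisfies $\int\Gamma(f)=\cE(f)$, and extends by continuity to the domain of $\cE$.

Let $(f_i)$ and $(h_i)$ be tight and let $(z_i)\in\cB$ represent zero. By \eqref{tight} and the $L^1$-convergence just proved,
\[
E(f_ih_i,z_i)=E(f_i,h_iz_i)+E(h_i,f_iz_i)-2\int z_i\langle\nabla f_i,\nabla h_i\rangle\to0 .
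\]
Taking for $z_i$ the difference of $f_ih_i$ and a tight representative of $fh$, we see that $(f_ih_i)$ is tight. So the Leibniz rule passes to the limit. It follows that $\Gamma$ is the carr\'e du champ, that the chain rule holds, and that $\cE$ is strongly local.

For $(f_i)\in\cB$ the function $\Gamma(P_tf)$ is represented by $|\Theta_t|^2$, so it is bounded and has finite energy. For $f\in L^\infty$ we apply this to a representative of $P_{t/2}f$. Finally, Lemma \ref{dom} with $\Phi=\Theta_r$ gives
\[
|\Theta_{r+t}|^2+\frac{2t}n|D\Theta_{r+t}|^2\le P_t|\Theta_r|^2 .
\]
By Proposition \ref{inter}, the limit of this inequality is \eqref{eBL} for $P_rf$. Such functions are dense in the domain of $\cE$.
\end{proof}

We do not yet know that $L^2(m)$ is separable. Compactness comes from the following variant of an argument of Rothaus \cite{Rot}.

\begin{lem}\label{ultra}
For $t>0$ the operator $P_t\colon L^2(m)\to L^\infty(m)$ is compact.
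\end{lem}

\begin{proof}
Let $u_0$ be a probability density which is bounded above and away from zero, and let $u=P_tu_0$ with $t>0$. By Proposition \ref{BL}, the functions $a=\Delta\log u$ and $b=\Gamma(\log u)$ are bounded and have finite energy. Moreover $\Delta u=u(a+b)$. The Fisher information $I=\int ub=-\int ua=-\int\Delta u\log u$ has derivative
\[
I'=-\int a\,\Delta u-\int\frac{(\Delta u)^2}u=-J,\qquad J:=\int u\,(2a^2+3ab+b^2).
\]
Apply \eqref{eBL} to $\log u$, integrate against $u$ and differentiate at time zero. Since $\int u\,\Gamma(\log u,a)=-\int u(a^2+ab)$, this gives $\frac2n\int ua^2\le J$. From $(b+3a)^2\ge0$ we then get $\int ub^2\le CJ$, where $C$ depends only on $n$. The spectral gap and $\Delta\sqrt u=\sqrt u\,(\frac a2+\frac b4)$ imply
\[
I=4\cE(\sqrt u)\le4\int(\Delta\sqrt u)^2\le CJ .
\]
Also $I^2\le\int ua^2\le CJ$. Thus $I\le-CI'/(1+I)$. The entropy $\int u\log u$ has derivative $-I$ and tends to zero as $t\to\infty$, so $\int u\log u\le C\log(1+I)$.

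By approximation and Jensen's inequality, every $f$ of finite energy with $\|f\|_2=1$ satisfies
\[
-2\log\|f\|_1\le\int f^2\log f^2\le C\log(1+4\cE(f)).
\]
This is a Nash inequality. Hence $P_t\colon L^2\to L^\infty$ is bounded, see \cite[Section 6.3]{BGL}. Since $m$ is finite, $P_t$ is Hilbert--Schmidt on $L^2$. The claim follows from $P_t=P_{t/2}P_{t/2}$.
\end{proof}

We use the following characterisation from \cite[Corollary 4.18]{AGS} and \cite{EKS}. Let $\cE$ be a strongly local Dirichlet form with carr\'e du champ and $\cE(1)=0$ on a compact metrisable space with a probability measure of full support. Suppose that all functions with $\Gamma(f)\le1$ have continuous representatives, that
\begin{equation}\label{dist}
d(x,y)=\sup\{f(x)-f(y)\mid\Gamma(f)\le1\}
\end{equation}
is a metric inducing the topology, and that \eqref{eBL} holds. Then the space is $\RCD(0,n)$ with energy $\cE$.

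\begin{prop}\label{space}
The Dirichlet space $(L^2(m),\cE)$ is that of a compact $\RCD(0,n)$ space $X$.
\end{prop}

\begin{proof}
The set $\mathcal L=\{f\mid\Gamma(f)\le1,\ \int f=0\}$ is bounded in $L^2$. By \eqref{eBL}, its elements satisfy $\|f-P_tf\|_\infty\le\sqrt{2nt}$. So $\mathcal L$ is precompact in $L^\infty$ by Lemma \ref{ultra}. The span of $\mathcal L$ and the constants is an algebra. It contains $P_tL^\infty$ and is therefore dense in $L^2$. Let $X$ be the spectrum of its closure in $L^\infty$, with the induced measure of full support. Then $\mathcal L$ is equicontinuous on $X$ and separates points, so \eqref{dist} metrises $X$. The quoted characterisation applies.
\end{proof}

Let $w_0,w_1,\dots$ be an orthonormal basis of eigenfunctions on $X$, with eigenvalues $\mu_0\le\mu_1\le\dots$. They are continuous and embed $X$ into $\R^{\mathbb N}$. Since $w_k=e^{\mu_k}P_1w_k$, they have tight representatives $(w_{k,i})_i$ with
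\begin{equation}\label{eig}
\|\Delta w_{k,i}+\mu_kw_{k,i}\|_2\to0 .
\end{equation}
The joint distribution of the $w_{k,i}$ converges to that of the $w_k$. Composing $(w_{k,i})_k\colon M_i\to\R^{\mathbb N}$ with a Borel nearest point map to $X$, we obtain $\pi_i\colon M_i\to X$ with
\begin{equation}\label{maps}
(\pi_i)_*m_i\to m,\qquad\|w_{k,i}-w_k\circ\pi_i\|_2\to0 .
\end{equation}
In particular, our notion of $L^2$-convergence agrees with that of Definition \ref{conv}.

\begin{lem}\label{cpt}
For $\eta>0$ there is $N$ such that, for large $i$, the orthogonal projection $\Pi_i$ onto the span of $w_{0,i},\dots,w_{N,i}$ satisfies
\[
\|f-\Pi_if\|_2^2\le\eta\bigl(E(f)+\|f\|_4^2\bigr)\qquad\text{for all }f\in W^{1,2}(M_i)\cap L^4(M_i).
\]
\end{lem}

\begin{proof}
Choose $N$ such that all remaining eigenvalues exceed $2/\eta$. Suppose $E(f_i)+\|f_i\|_4^2=1$. The truncations of $f_i$ belong to $\cB$ and approximate $f_i$ in $L^2$, uniformly in $i$. Hence $f_i\to f$ in $L^2$ with $\cE(f)\le1$, and $\lim\|f_i-\Pi_if_i\|_2^2\le\eta/2$.
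\end{proof}

\section{A lower bound for the entropy of the heat kernel}\label{s:entropy}

The construction of $X$ used normalised measures. In this section we recover information on $v=\lim\vol(M_i)\in[0,\infty]$. Let $p_t^i$ and $p_t$ be the heat kernels of $M_i$ and $X$ with respect to $m_i$ and $m$. The kernel $p_t$ is continuous and positive, and it satisfies Gaussian bounds \cite{JLZ}.

\begin{thm}\label{entropy}
For all $x\in X$ and $0<t<\frac12$,
\[
\log v\le\frac n2\log(4\pi et)+\int p_t(x,\cdot)\log p_t(x,\cdot)\,dm .
\]
\end{thm}

We have to follow the heat kernel of $M_i$ through all scales, so errors must be summable over dyadic scales. Throughout this section $C$ depends only on $n$.

For $y\in M$ let $\xi_y\in S_y$ be a unit spinor, depending measurably on $y$, with $\psi(y)=|\psi(y)|\xi_y$. Put
\[
u_r=p_r^i(y,\cdot),\qquad\Psi_r=Q_r(\cdot,y)\xi_y,\qquad\sigma=\frac\Psi u,\qquad Z=\frac{D\Psi}u,\qquad\kappa_y(r)=1-\int u_r|\sigma_r|^2 .
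\]
By Lemma \ref{dom} and the Leibniz rule,
\begin{equation}\label{Z}
|\sigma|\le1,\qquad|\sigma|\,|\nabla\log u|\le|Z|+\sqrt n\,|\nabla\sigma| .
\end{equation}
Both $Y=\sigma$ and $Y=Z$ solve
\begin{equation}\label{drift}
\partial_rY=-\nabla^*\nabla Y+2\nabla_{\nabla\log u}Y-sY .
\end{equation}

The first estimate below is a spinorial version of the integrated Li--Yau inequality.

\begin{lem}\label{moments}
For $0<r\le1$ and all $y$,
\[
\int u_r|Z_r|^2\le\frac n{2r},\qquad\int u_r|Z_r|^4\le\frac C{r^2},\qquad2\int_0^r\!\!\int u|\nabla\sigma|^2\le\kappa_y(r).
\]
The function $\kappa_y$ is non-decreasing, and $\int\kappa_y(r)|\psi(y)|^2dm(y)\le4\eps r$.
\end{lem}

\begin{proof}
Let $F_q=\int u|Z|^q$. By \eqref{drift}, $F_2'\le-2\int u|\nabla Z|^2$ and $F_4'\le-4\int u|Z|^2|\nabla Z|^2$. Since $uZ=D\Psi$ and $|\Psi|\le u$, integration by parts gives
\begin{align*}
F_2&=\int\langle DZ,\Psi\rangle\le\Bigl(n\int u|\nabla Z|^2\Bigr)^{1/2},\\
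F_4&=\int\langle D(|Z|^2Z),\Psi\rangle\le CF_4^{1/4}\Bigl(\int u|Z|^2|\nabla Z|^2\Bigr)^{1/2}.
\end{align*}
Thus $F_2'\le-\frac2nF_2^2$ and $CF_4'\le-F_4^{3/2}$. This proves the first two estimates. Equation \eqref{drift} also gives $\kappa_y'\ge2\int u|\nabla\sigma|^2$, and $\kappa_y\ge0$.

Finally, $Q_r\psi=e^{-\eps r}\psi$ implies
\[
e^{-2\eps r}|\psi(y)|^2=\Bigl(\int\langle\Psi_r,\psi\rangle\Bigr)^2\le(1-\kappa_y(r))\,P_r|\psi|^2(y).
\]
Hence $\kappa_y(r)e^{-2\eps r}|\psi|^2\le\kappa_y(r)P_r|\psi|^2\le P_r|\psi|^2-e^{-2\eps r}|\psi|^2$ at $y$. Now integrate over $y$ and use $e^{2\eps r}-1\le4\eps r$.
\end{proof}

\begin{lem}\label{kernel}
For $0<t<\frac12$ there are $t_i\to t$ such that
\[
\iint\bigl|p^i_{t_i}(y,x)-p_t(\pi_iy,\pi_ix)\bigr|\,dm_i(x)\,dm_i(y)\to0 .
\]
\end{lem}

\begin{proof}
Since $\kappa\le1$ and $\||\psi|^2-1\|_1\to0$, Lemma \ref{moments} gives $\int\kappa_y(1)\,dm(y)\to0$. So there are times $t_i\to t$ at which the mean over $y$ of $\int u|\nabla\sigma|^2$ is at most $1$. At these times consider $F(x,y)=\sqrt u\,|\sigma|$. Its $L^2$-distance from $k_i=(p^i_{t_i})^{1/2}$ tends to zero. We have $\int F(x,y)^2dm(y)\le1$ for every $x$, and $\int E(F(\cdot,y))\,dm(y)\le C/t$ by \eqref{Z}.

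Expand $F$ in an orthonormal basis in the variable $y$, and replace the basis vectors by independent standard Gaussian variables. The resulting random function $f(x)$ satisfies $\EE\|f\|_4^2\le\sqrt3$. Applying Lemma \ref{cpt} to $f$ and taking expectations, we get
\[
\lim\|k_i-(\Pi_i\otimes1)k_i\|_2^2\le C\eta/t .
\]
As $k_i$ is symmetric, the same holds with $\Pi_i\otimes\Pi_i$. Since $\eta$ is arbitrary, $k_i$ converges in $L^2$ to a function $k$ on $X\times X$. Hence $p^i_{t_i}\to k^2$ in $L^1$. Testing with $w_{j,i}\otimes w_{l,i}$ and using \eqref{eig} shows $k^2=p_t$.
\end{proof}

The next lemma says that distant scales are almost independent.

\begin{lem}\label{indep}
Let $0<2\rho\le\tau\le1$, let $h\colon M\to[0,1]$ be measurable, and put $h_r=P_{\tau-r}h$. Then
\[
\int u_\rho h_\rho^2-\int u_{\rho/2}h_{\rho/2}^2\le C\bigl((\rho/\tau)^{1/2}+\kappa_y(\tau)^{1/4}\bigr).
\]
\end{lem}

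\begin{proof}
Write $\kappa=\kappa_y(\tau)$ and $\Xi_r=Q_{\tau-r}(h\sigma_\tau)$. By Lemma \ref{dom}, $|\Xi_r|\le h_r$, and $|D\Xi_r|\le C\tau^{-1/2}$ for $r\le\rho$. The integral $\int u_r(h_r-\langle\Xi_r,\sigma_r\rangle)$ has a non-negative integrand and does not depend on $r$. At $r=\tau$ it is at most $\kappa$. Consequently
\[
\int u_r|\Xi_r-h_r\sigma_r|^2\le2\kappa,
\]
and $G(r)=\int h_r\langle\Xi_r,\Psi_r\rangle$ differs from $\int u_rh_r^2$ by at most $\kappa$.

The heat equations give $G'=2\int\langle\nabla_{\nabla h}\Xi,\Psi\rangle$. We apply \eqref{SL} to the pairs $(\Xi,h\Psi)$ and $(h\Xi,\Psi)$ and subtract. This turns the formula for $G'$ into
\[
G'=2\int\langle D\Xi,\nabla h\cdot\Psi\rangle+\langle\Xi,\nabla h\cdot D\Psi+\nabla_{\nabla h}\Psi\rangle .
\]
Insert $\Psi=u\sigma$. The terms containing $\nabla u$ add up to $\langle\Xi,(\nabla h\wedge\nabla u)\cdot\sigma\rangle$. Here we may replace $\Xi$ by $\Xi-h\sigma$, since $2$-vectors act skew-symmetrically. With \eqref{Z} we obtain
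\[
|G'|\le C\int u|\nabla h|\bigl(\tau^{-1/2}+|\Xi-h\sigma|\,|Z|+|\nabla\sigma|\bigr).
\]
Integrate over $[\rho/2,\rho]$ and apply H\"older's inequality. The claim follows from Lemma \ref{moments}, from $\int u|\Xi-h\sigma|^4\le8\kappa$, and from $2\int_0^\tau\!\int u|\nabla h|^2\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
Take $t_i$ from Lemma \ref{kernel}, and put $r_j=2^{-j}t_i$ and $\kappa_j=\kappa_y(r_j)$. By Lemma \ref{moments}, the integral of $\sum_j2^{j/2}\kappa_j$ against $|\psi|^2m$ is at most $C\eps$. Hence, for $y$ outside a set of measure $o(1)$,
\begin{equation}\label{goody}
\kappa_j\le\sqrt\eps\,2^{-j/2}\ \text{ for all }j\ge0,\qquad\|u_{t_i}-p_t(\pi_iy,\pi_i\,\cdot)\|_1=o(1).
\end{equation}
Since $m$ has full support, we can choose such $y=y_i$ with $\pi_i(y_i)\to x$. Fix $K$ with $1/K<p_t<K$ on $X\times X$.

Let $B_r$ be the diffusion on $M$ with generator $\Delta$ which starts at $y$. Let $\cF_r$ be its filtration and $\ell_r=\log u_r(B_r)$. Consider the event
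\[
A=\bigl\{|\ell_{t_i}|\le\log K\bigr\}\cap\bigl\{|\sigma_r(B_r)|\ge\tfrac12\text{ for all }0<r\le t_i\bigr\}.
\]
We use time reversal as in F\"ollmer \cite{Fol}. The reversed process is a diffusion with generator $\Delta+2\nabla_{\nabla\log u_r}$. By \eqref{drift}, $1-|\sigma_r(B_r)|^2$ is a non-negative supermartingale in reversed time. Therefore
\begin{equation}\label{max}
\PP\bigl(|\sigma_r(B_r)|<\tfrac12\text{ for some }r\le r_k\bigr)\le\tfrac43\kappa_k .
\end{equation}
Together with \eqref{goody}, this shows
\begin{equation}\label{limA}
\PP(A)\to1,\qquad\EE[\ell_{t_i}1_A]\to\int p_t(x,\cdot)\log p_t(x,\cdot)\,dm .
\end{equation}

\medskip\noindent\underline{Step 1:}
Let $\gamma_j^2$ be the variance of $\PP(A\mid\cF_{r_j})$. We claim that $\sum_j\gamma_j\to0$.

Let $l\ge2$ and $k=\lfloor l/2\rfloor$. Dropping the condition on $\sigma_r$ for $r<r_k$ changes $A$ by an event of probability at most $\frac43\kappa_k$. By the Markov property, the conditional probability of the new event given $\cF_r$, $r\le r_k$, has the form $h_r(B_r)$, with $h_r$ as in Lemma \ref{indep} for $\tau=r_k$. Hence
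\[
\bigl\|\PP(A\mid\cF_{r_l})-\PP(A\mid\cF_{r_{l+1}})\bigr\|_2^2\le C\bigl(2^{-(l-k)/2}+\kappa_k^{1/4}\bigr)\le C2^{-l/16}.
\]
We sum over $l\ge j$ and use the triviality of $\cF_{0+}$ to get $\gamma_j^2\le C2^{-j/16}$. Since also $\gamma_j^2\le1-\PP(A)\to0$, the claim follows.

\medskip\noindent\underline{Step 2:}
We estimate the change of $\ell$ on one scale. In reversed time, $\ell$ has drift $|\nabla\log u|^2$, and its martingale part has quadratic variation $2|\nabla\log u|^2dr$. Let $b=|\nabla\log u|\,1_{\{|\sigma|\ge1/2\}}$. Let $N_j$ be the stochastic integral of $1_{\{|\sigma|\ge1/2\}}$ against the martingale part over $[r_{j+1},r_j]$. On $A$ we have
\[
\ell_{r_{j+1}}-\ell_{r_j}=N_j+\int_{r_{j+1}}^{r_j}b_r^2(B_r)\,dr .
\]
By \eqref{Z}, $b\le|Z|+2(1-|\sigma|)|Z|+C|\nabla\sigma|$. Lemma \ref{moments} and $\int u_r(1-|\sigma_r|)^4\le\kappa_y(r)$ give
\[
\EE\int_{r_{j+1}}^{r_j}(b_r^2-|Z_r|^2)_+(B_r)\,dr\le C\kappa_j^{1/4}.
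\]
The variable $Y_j=N_j+\int_{r_{j+1}}^{r_j}|Z_r|^2(B_r)\,dr$ is $\cF_{r_j}$-measurable. By the same lemma, $\EE Y_j\le\frac n2\log2$ and $\|Y_j\|_2\le C$. Its covariance with $1_A$ is thus at most $C\gamma_j$. We conclude that
\begin{equation}\label{scale}
\EE\bigl[(\ell_{r_{j+1}}-\ell_{r_j})1_A\bigr]\le\PP(A)\,\frac n2\log2+C\bigl(\gamma_j+\kappa_j^{1/4}\bigr).
\end{equation}

\medskip\noindent\underline{Step 3:}
Fix $i$. By the short time asymptotics of the heat kernel on a smooth closed manifold,
\[
\ell_{r_j}+\frac n2\log(4\pi er_j)-\log\vol(M_i)
\]
is bounded in $L^2(\PP)$, and its mean tends to zero as $j\to\infty$. Since $\gamma_j\to0$, so does its integral over $A$. Summing \eqref{scale} over $j$ therefore gives
\[
\PP(A)\Bigl(\log\vol(M_i)-\frac n2\log(4\pi et_i)\Bigr)\le\EE[\ell_{t_i}1_A]+C\sum_j\bigl(\gamma_j+\kappa_j^{1/4}\bigr).
\]
The theorem follows from \eqref{goody}, \eqref{limA} and Step 1.
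\end{proof}

\section{Regularity of non-collapsed limits}\label{s:reg}

In this section we assume $\dim X=n$. Then $m=\cH^n/\cH^n(X)$ by \cite{Hon}, and $\tr\Hess=\Delta$ by \cite{Han}.

\begin{thm}\label{reg}
Assertions (a) and (b) of Theorem \ref{B} hold.
\end{thm}

We use the second order calculus of \cite{Gig}. Let $\cT$ be the space of Lipschitz functions in the domain of $\Delta$. For functions in $\cT$, the Hessian lies in $L^2$ and is given by the Koszul formula
\begin{equation}\label{Kos}
2\Hess f(\nabla f',\nabla f'')=\Gamma(f',\Gamma(f,f''))+\Gamma(f'',\Gamma(f,f'))-\Gamma(f,\Gamma(f',f'')).
\end{equation}
Harmonic functions on open subsets agree locally with functions in $\cT$.

\begin{lem}\label{fields}
Every $f\in\cT$ has a smooth tight representative $(f_i)$ with $\|\Delta f_i\|_2$ bounded. There are vector fields $V_i$, uniformly bounded in $L^\infty\cap W^{1,2}$, with $\|V_i-\nabla f_i\|_2\to0$.
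\end{lem}

\begin{proof}
For $P_tf$ take $V=\sum_j\langle\Theta_t,e_j\cdot\varphi\rangle e_j$, where $(e_j)$ is a local orthonormal frame. By Proposition \ref{inter}, \eqref{SL} and \eqref{phi}, it approximates the gradient in $L^2$, and $\lim\|\nabla V\|_2\le C\|\Delta P_tf\|_2\le C\|\Delta f\|_2$. Since $\Gamma(P_tf)\le\|\Gamma(f)\|_\infty$, these properties survive truncating $V$ at length $1+\|\Gamma(f)\|_\infty^{1/2}$. All bounds are now independent of $t$. Let $t\to0$ slowly as $i\to\infty$.
\end{proof}

We view $V_i$ also as a $1$-form. If $\beta_i$ are $2$-forms bounded in $W^{1,2}$, then
\begin{equation}\label{closed}
\int\langle dV_i,\beta_i\rangle=\int\langle V_i-df_i,d^*\beta_i\rangle\to0 .
\end{equation}

Next we encode a spinor by a tensor. Let $\mathcal C\subset\End(\Cl_n)$ be the algebra generated by the right multiplications and the grading. It commutes with $\Spin(n)$ and acts on $S$ by parallel endomorphisms. For $\xi\in\Cl_n$ let $\mathbf T(\xi)$ be the collection consisting of the volume form of $\R^n$ and the tensors
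\[
(v_1,\dots,v_p)\mapsto\langle v_1\cdots v_p\cdot\xi,\,c\,\xi\rangle,\qquad0\le p\le n,
\]
where $c$ runs through a basis of $\mathcal C$. Products of left multiplications and elements of $\mathcal C$ span $\End(\Cl_n)$, because they span an algebra containing exterior and interior multiplication on $\Cl_n\cong\Lambda^*\R^n$. Hence $\xi\otimes\xi$ is a linear function of $\mathbf T(\xi)$.

Let $\cK$ be the compact set $\mathrm O(n)\cdot\{\mathbf T(\xi)\mid|\xi|=1\}$. An element of $\mathfrak{so}(n)$ which annihilates $\mathbf T(\xi)$ annihilates $\xi$. The usual proof that parallel spinors force Ricci-flatness \cite{Hit} now shows, for an algebraic curvature tensor $R$ and $T_0\in\cK$,
\begin{equation}\label{alg}
R(v,w)\cdot T_0=0\text{ for all }v,w\quad\Longrightarrow\quad\mathrm{Ric}(R)=0 .
\end{equation}

\begin{prop}\label{tensor}
There is a measurable tensor field $T$ on $X$ whose components in orthonormal frames lie in $\cK$, and which is parallel in the following sense. For each of its components and $f^0,\dots,f^p\in\cT$, the function $T(\nabla f^1,\dots,\nabla f^p)$ lies in $W^{1,2}(X)$, and
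\begin{equation}\label{par}
\Gamma\bigl(f^0,T(\nabla f^1,\dots,\nabla f^p)\bigr)=\sum_{k=1}^pT(\nabla f^1,\dots,\nabla_{\nabla f^0}\nabla f^k,\dots,\nabla f^p).
\end{equation}
The volume form $\vartheta$ contained in $T$ satisfies, for all Lipschitz functions $f^k$,
\begin{equation}\label{stokes}
\int\vartheta(\nabla f^1,\dots,\nabla f^n)\,dm=0 .
\end{equation}
\end{prop}

\begin{proof}
Let $V^k$ be the fields of Lemma \ref{fields} for $f^k$. The sequence $\mathbf T(\varphi)(V^1,\dots,V^p)$ belongs to $\cB$. Denote the function it represents by $T(\nabla f^1,\dots,\nabla f^p)$.

Let $W^1,\dots,W^n$ be the fields for $n$ further functions in $\cT$. Let $G$ be their Gram determinant, with cofactors $G_{ab}$. Every tangent vector $Y$ of $M_i$ satisfies
\begin{equation}\label{cramer}
G\,Y=\sum_{a,b}G_{ab}\langle Y,W^a\rangle W^b .
\end{equation}
Inner products of our fields represent the corresponding inner products of gradients. Since $\dim X=n$, countably many of the sets on which the limit of $G$ is positive cover almost all of $X$. On these sets \eqref{cramer} shows that $T$ is a tensor. It takes values in $\cK$ since $|\varphi|\to1$ in measure.

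Write $a_i\rightharpoonup a$ if $\int\chi_ia_i\to\int\chi a$ for all $(\chi_i)\in\cB$. For $a_i$ bounded in $L^2$ it suffices to test with tight $(\chi_i)$. If $(z_i)\in\cB$, then
\[
\int\chi_i\langle\nabla f^0_i,\nabla z_i\rangle=E(f^0_i,\chi_iz_i)-\int z_i\langle\nabla f^0_i,\nabla\chi_i\rangle .
\]
So \eqref{tight} and Proposition \ref{BL} give $\langle V^0,\nabla z_i\rangle\rightharpoonup\Gamma(f^0,z)$. The Koszul formula holds for our vector fields up to terms of the form $dV(V',V'')$, and these tend weakly to zero by \eqref{closed}. By \eqref{Kos}, $\langle\nabla_{V^0}V^k,W^a\rangle$ therefore converges weakly to the corresponding component of $\Hess f^k$.

Now differentiate $\mathbf T(\varphi)(V^1,\dots,V^p)$ along $V^0$, multiply by $G$, and apply \eqref{cramer} to $Y=\nabla_{V^0}V^k$. The terms containing $\nabla\varphi$ tend to zero, and the coefficients of $\langle\nabla_{V^0}V^k,W^a\rangle$ belong to $\cB$. The weak limit is \eqref{par}, multiplied by the limit of $G$.

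For \eqref{stokes}, replace $V^1$ by $df_i^1$ in the normalised integral of $V^1\wedge\dots\wedge V^n$, integrate by parts and use \eqref{closed}. This proves the claim for $f^k\in\cT$. For Lipschitz functions, apply it to $P_tf^k$ and let $t\to0$.
\end{proof}

Let $u\colon B_r(x)\to\R^n$ be harmonic and put $g^{ab}=\Gamma(u^a,u^b)$. Its \emph{excess} is
\[
\ex(u,x,r)=\fint_{B_r(x)}|(g^{ab})-1| .
\]
We recall some standard facts, see \cite[Section 3]{BNS} and \cite{Gig}. Bochner's inequality says that $\Delta|\nabla f|^2\ge2|\Hess f|^2$, as measures, for harmonic $f$. If $\ex\le1$, it implies
\begin{equation}\label{hess}
\sup_{B_{3r/4}(x)}|\nabla u|\le C,\qquad r^2\fint_{B_{3r/4}(x)}|\Hess u|^2\le C\ex .
\end{equation}
As $\ex\to0$, the map $u$ becomes an $o(r)$-Gromov--Hausdorff approximation from $B_{3r/4}(x)$ to a Euclidean ball. Conversely, around the centre of an almost Euclidean ball there are harmonic maps of small excess.

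\begin{lem}\label{decay}
There are $\theta,\ex_0\in(0,1)$ and $C$ with the following property. If $\ex=\ex(u,x,r)\le\ex_0$, then there is a matrix $A$ with $|A-1|\le C\ex$ and $\ex(Au,x,\theta r)\le\ex/2$.
\end{lem}

\begin{proof}
The case $\ex=0$ is trivial. Consider a sequence of balls and maps with $0<\ex\to0$. Rescale to $r=1$, assume $u(x)=0$, and integrate with respect to $\cH^n$. We pass to subsequences freely. Norms are taken on $B=B_{3/4}(x)$.

Put $h^{ab}=g^{ab}-\delta^{ab}$ and $\partial^c=\Gamma(u^c,\cdot)$. Write the array of all $T(\nabla u^{a_1},\dots,\nabla u^{a_p})$ as $\bar T+\tau$, where $\bar T$ is its mean over $B$. By \eqref{par}, $|\nabla h|+|\nabla\tau|\le C|\Hess u|$. So $h/\sqrt\ex$ and $\tau/\sqrt\ex$ are bounded in $W^{1,2}(B)$, and hence in some $L^q(B)$ with $q>2$. Since $\|h\|_1\le C\ex$, we get $\|h\|_2=o(\sqrt\ex)$. We may assume $\bar T\to T_0\in\cK$.

By \eqref{Kos}, $\Hess u^a(\nabla u^c,\nabla u^b)$ equals
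\[
L_c(h)^{ab}=\tfrac12\bigl(\partial^ch^{ab}+\partial^bh^{ac}-\partial^ah^{bc}\bigr).
\]
The gradients $\nabla u^b$ are orthonormal up to an error $O(|h|)$. Hence \eqref{par} and $\tr\Hess u^a=0$ give
\[
\partial^c\tau=L_c(h)\cdot\bar T+O\bigl((|h|+|\tau|)|\Hess u|\bigr),\qquad\sum_bL_b(h)^{ab}=O\bigl(|h|\,|\Hess u|\bigr),
\]
where matrices act on tensors as derivations.

For a function $z$ let $[z]=u_*(z\,\cH^n|_B)$. If $\chi$ is a test function on the Euclidean ball of radius $\frac34$, harmonicity of $u$ implies
\[
\int\chi(u)\,\partial^cz=-\int(\partial_c\chi)(u)\,z+O\bigl(\|h\|_2\|z\|_2\bigr).
\]
We obtain equations for distributions on the Euclidean ball, where $L_c$ is now formed with ordinary derivatives:
\begin{equation}\label{lin}
\partial_c[\tau]=L_c([h])\cdot\bar T+O\bigl(\sqrt\ex\,(\|h\|_2+\|\tau\|_2)\bigr),\qquad\sum_bL_b([h])^{ab}=o(\ex).
\end{equation}
By the Rellich theorem for converging spaces \cite{AH}, $\tau/\sqrt\ex$ converges strongly in $L^2$. Its limit has mean zero, and it is constant by \eqref{lin}. Thus $\|\tau\|_2=o(\sqrt\ex)$, and the first error in \eqref{lin} is $o(\ex)$ as well.

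Let $\bar h$ be a weak limit of the measures $[h]/\ex$. We eliminate $[\tau]$ from \eqref{lin} by taking the curl, and divide by $\ex$. This gives
\[
\bigl(\partial_dL_c(\bar h)-\partial_cL_d(\bar h)\bigr)\cdot T_0=0,\qquad\sum_b\partial_b\bar h^{ab}=\tfrac12\partial_a\tr\bar h .
\]
The bracket is, up to sign, the linearised curvature tensor of $\bar h$. By \eqref{alg} its scalar curvature vanishes, that is, $\sum\partial_a\partial_b\bar h^{ab}=\Delta\tr\bar h$. Together with the second equation, this shows $\Delta\tr\bar h=0$. Consequently
\[
\int\chi(u)\,d(\Delta\tr h)=\int\sum_{a,b}g^{ab}(\partial_a\partial_b\chi)(u)\,\tr h=o(\ex).
\]
The matrix-valued measure $\Delta h$ is positive semidefinite by Bochner's inequality. Its total variation on $B_{1/2}(x)$ is therefore $o(\ex)$.

Let $H$ be the harmonic function on $B_{1/2}(x)$ with the boundary values of $h$. Testing the subharmonic functions $\sum\xi_a\xi_b(h-H)^{ab}$ with the bounded solution of $-\Delta\zeta=1$ with zero boundary values, we find $\int_{B_{1/2}}|h-H|=o(\ex)$. By the gradient estimate for harmonic functions, $|H|+|\nabla H|\le C\ex$ on $B_{1/4}(x)$. Hence
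\[
\fint_{B_\theta(x)}|h-H(x)|\le C\theta\,\ex+o(\ex),
\]
where $C$ depends only on $n$. Choose $\theta=\theta(n)$ small and $A=(1+H(x))^{-1/2}$. The conclusion of the lemma then holds eventually along a subsequence of every sequence with $\ex\to0$. This proves the existence of $\ex_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
\underline{Step 1:} \emph{Smoothness.}
Let $x$ be the centre of a ball which is sufficiently close to a Euclidean one. This applies to every $x\in\Xr$. Choose a harmonic map $u$ of small excess, and iterate Lemma \ref{decay} at all points near $x$. The products of the matrices converge geometrically, and the excess decays like a power of the radius.

It follows that $(g^{ab})$ is H\"older continuous and close to the identity near $x$. By \eqref{hess}, \eqref{par} and the Poincar\'e inequality, the components of $T$ are H\"older continuous too. At every nearby point and every small scale, $u$ is a Gromov--Hausdorff approximation up to these matrices, with relative error tending to zero with the scale. Hence a neighbourhood of $x$ lies in $\Xr$, and $u$ is bi-Lipschitz on it. The image is open by Reifenberg's theorem and invariance of domain. In this chart $X$ is given by the Riemannian metric $g=(g^{ab})^{-1}\in C^0\cap W^{1,2}$.

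Choose an orthonormal frame of class $C^0\cap W^{1,2}$ which is positive for $\vartheta$. Let $\omega\in L^2$ be its connection form. Since $\xi\mapsto\mathbf T(\xi)$ is a smooth double covering of its image on the unit sphere, we can locally write $T=\mathbf T(\xi)$ with $\xi\in C^0\cap W^{1,2}$. Equation \eqref{par} becomes $d\xi+\omega\cdot\xi=0$.

The curvature $d\omega+\omega\wedge\omega$ is a functional on compactly supported fields of class $L^\infty\cap W^{1,2}$, and this class is closed under products. The curvature annihilates $\xi$, and it satisfies the first Bianchi identity by approximation of $g$. So the computation behind \eqref{alg} applies, and $g$ is weakly Ricci-flat. In our harmonic coordinates this means
\[
\Delta_gg^{ab}=2\langle\Hess u^a,\Hess u^b\rangle .
\]
This is a diagonal elliptic system with quadratic growth in the gradient. Its continuous weak solutions are smooth \cite[Chapter 8]{LU}.

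Thus $\Xr$ is an open smooth Ricci-flat manifold, oriented by $\vartheta$, on which $T$ is parallel. The stabiliser of $\xi$ in $\Spin(n)$ maps isomorphically onto the stabiliser of $\mathbf T(\xi)$ in $\mathrm{SO}(n)$. Hence $T$ defines a spin structure with a parallel spinor on $\Xr$.

\medskip\noindent\underline{Step 2:} \emph{The singular set.}
Let $Y$ be a pointed limit of blow-ups of $X$, with possibly varying base points. Tangent cones of such spaces are again of this kind. By Step 1 and Anderson's $\eps$-regularity theorem \cite{And}, the convergence is smooth near regular points of $Y$. The regular part of $Y$ is thus Ricci-flat and carries a parallel tensor with values in $\cK$.

First, $Y$ is not a half-space. Indeed, compactly supported Lipschitz functions on $Y$ are limits of uniformly Lipschitz functions with bounded supports. Their Jacobians converge weakly on compact subsets of the regular part. The remaining set has small measure by volume convergence \cite{DG}. So \eqref{stokes} holds on $Y$, whereas it fails on a half-space.

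Second, $Y$ is not the product of $\R^{n-2}$ with a two-dimensional cone of angle $\beta<2\pi$. The holonomy around the axis would preserve $\mathbf T(\xi)$, so $\cos\frac\beta2+\sin\frac\beta2\,e_1e_2$ would map $\xi$ to $\pm\xi$. This is impossible, since $e_1e_2\xi$ is a unit vector orthogonal to $\xi$.

It follows that a cone $Y$ which splits off $\R^{n-2}$ is Euclidean. If $Y=\R^{n-3}\times C(\Sigma)$, then $\Sigma$ is therefore a smooth closed surface. It has curvature $1$ and is orientable, so $Y=\R^n$ again. Thus no tangent cone at a point of $X\setminus\Xr$ splits off $\R^{n-3}$. By the stratification theorem of \cite{DG}, the set of such points has Hausdorff dimension at most $n-4$.
\end{proof}

\section{Proof of Theorems \ref{A}, \ref{B} and \ref{C}}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{A}]
Let $X$ be the space of Proposition \ref{space}. The statements \eqref{eig}, \eqref{maps} and Lemma \ref{cpt} for $\eta=1,\frac12,\frac13,\dots$ form countably many conditions. They hold along the ultrafilter, hence along a subsequence.

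On this subsequence Lemma \ref{cpt} gives the compactness in Definition \ref{conv}(a). If $f_i\to f$, then \eqref{eig} gives $\liminf E(f_i)\ge\sum_{k\le N}\mu_k(f,w_k)^2$ for every $N$. This is the required lower semicontinuity. For (b), take $\sum_{k\le N_i}(f,w_k)w_{k,i}$ with $N_i$ increasing slowly, and truncate at $\pm\|f\|_\infty$.
\end{proof}

For Theorem \ref{B} we need a form of Allard's strong constancy lemma \cite{All}. We recall its short proof.

\begin{lem}\label{allard}
Let $\nu_i$ be non-negative measures of bounded mass, supported in a fixed ball of $\R^n$, which converge weakly to $\nu$. Suppose that there are $\eta_i\to0$ with
\[
\Bigl|\int\nabla\chi\,d\nu_i\Bigr|\le\eta_i\sup|\nabla\chi|+C\sup|\chi|\qquad\text{for all }\chi\in C_c^\infty(\R^n).
\]
Then $\nu_i\to\nu$ in total variation.
\end{lem}

\begin{proof}
The hypothesis is preserved by mollification, and total variation is lower semicontinuous. So we may assume that the $\nu_i$ are smooth and, by the Hahn--Banach theorem, that $\nabla\nu_i=\dv A_i+b_i$ with $\|A_i\|_1\to0$, $\|b_i\|_1$ bounded, and uniformly bounded supports. Then
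\[
\nu_i=\Delta^{-1}\dv\dv A_i+\Delta^{-1}\dv b_i .
\]
The second term is precompact in $L^1_{\mathrm{loc}}$. The first tends to zero as a distribution, and in measure by the weak type Calder\'on--Zygmund estimate. Its negative part is locally equi-integrable because $\nu_i\ge0$. Hence it tends to zero in $L^1_{\mathrm{loc}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We argue along the ultrafilter. Suppose first that $k=\dim X<n$. At almost every $x$ there is $c>0$ with $m(B_r(x))\ge cr^k$ for small $r$ \cite{AHT}. The Gaussian upper bound gives $p_t(x,\cdot)\le Ct^{-k/2}$. Letting $t\to0$ in Theorem \ref{entropy} yields $v=0$.

Now let $\dim X=n$. Assertions (a) and (b) are Theorem \ref{reg}. At $x\in\Xr$ the rescaled heat kernels converge to the Euclidean one \cite{AHT}. By the Gaussian bounds, the right hand side in Theorem \ref{entropy} tends to $\log\cH^n(X)$ as $t\to0$. Hence
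\begin{equation}\label{upper}
v\le\cH^n(X).
\end{equation}

Let $K\subset\Xr$ be a compact domain with smooth boundary. Choose a smooth embedding $F\colon\Xr\to\R^N$ and a cut-off function $\rho\in C_c^\infty(\Xr)$, $\rho\ge0$, which equals $1$ near $K$. The map $f=(\rho,\rho F)$ embeds $U=\{\rho>0\}$ and sends $X\setminus U$ to the origin. Its components lie in $\cT$. Let $f_i$ consist of their representatives from Lemma \ref{fields}. We compose $f_i$ with the retraction of a tubular neighbourhood of $f(U)$, and then with $f^{-1}$. This gives a smooth map $\iota_i$ from an open subset of $M_i$ to $U$. Over compact subsets of $U$, the distance between $\iota_i$ and $\pi_i$ tends to zero in measure.

Let $z$ be a coordinate chart in $U$ and put $z_i=z\circ\iota_i$. Let $\zeta\ge0$ be a smooth function with compact support in the part of the tube over the chart, and put $\zeta_i=\zeta\circ f_i$. By the chain rule and Proposition \ref{BL},
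\begin{equation}\label{gram}
\int\zeta_i\,\bigl|\langle\nabla z_i^a,\nabla z_i^b\rangle-g^{ab}(z_i)\bigr|\to0,
\end{equation}
and $\dv(\zeta_i\nabla z_i^b)$ is bounded in $L^1$. Test this divergence with $(\chi g_{bc})(z_i)$ and sum over $b$. By \eqref{gram}, the measures $\nu_i=(z_i)_*(\zeta_im_i)$ satisfy the hypothesis of Lemma \ref{allard}. A partition of unity now shows that $(\iota_i)_*m_i\to m$ in total variation on $K$.

Let $G_i$ be the open set of points of $\iota_i^{-1}(\operatorname{int}K)$ at which $|\iota_i^*g-g_i|<\eta_i$. If $\eta_i\to0$ slowly, then $m_i(\iota_i^{-1}(K)\setminus G_i)\to0$ by \eqref{gram}. Let $N_i(x)$ be the number of preimages of $x\in K$ in $G_i$. By the area formula,
\[
\frac{N_i}{\vol(M_i)}\to\frac1{\cH^n(X)}\qquad\text{in }L^1(K).
\]
In particular $N_i>0$ on most of $K$. Since $N_i$ takes integer values, this implies $v\ge\cH^n(X)$. With \eqref{upper} we obtain (c), and $N_i\to1$ in $L^1(K)$.

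Choose compact domains $G_i'\subset G_i$ with $\vol(G_i\setminus\operatorname{int}G_i')\to0$. Since $\iota_i$ is a local diffeomorphism on $G_i$, the points with at most one preimage in $G_i'$ form an open set. Let $\Omega_i$ be its preimage in $\operatorname{int}G_i'$. Then $\iota_i$ embeds $\Omega_i$, and $\vol(\Omega_i)\to\cH^n(K)$.

Finally, let $K$ exhaust $\Xr$ and pass to a diagonal subsequence on which the conditions used for Theorem \ref{A} hold as well. Replacing $\pi_i$ by $\iota_i$ on $\Omega_i$ does not affect \eqref{maps}. This proves (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose that no such constant exists. After rescaling, we obtain a sequence with $\lambda_1(M_i)=1$, $\scal_{g_i}\ge-\Lambda_i$, $\Lambda_i\to0$ and $\vol(M_i)\to\infty$. By Theorem \ref{B} the volumes have a bounded subsequence, a contradiction.
\end{proof}

\end{document}
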